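\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\GG{{\mathcal G}}
\def\OO{{\mathcal O}}
\def\mm{{\mathfrak m}}
\def\ff{{\mathbf f}}
\def\dd{{\rm d}}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[A Zilber--Pink problem for H\'enon maps]{Orbits through three curves and a Zilber--Pink problem for H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\tt Abstract.} {\it We answer, for H\'enon maps, the question of Corvaja and Zannier on orbits meeting three given curves: there are only finitely many such orbits, unless two of the curves lie in one orbit or one of them is fixed pointwise by an involution reversing the dynamics. We derive this from a statement of Zilber--Pink type for the powers of the plane, which also contains the dynamical Manin--Mumford and Mordell--Lang problems for these maps. We prove that statement, over $\C$, for all subvarieties of dimension at most three or of codimension at most two, for all non-degenerate subvarieties, and for the points of bounded height on an arbitrary subvariety. The main tool is a Bogomolov theorem, in any dimension, for forward canonical heights.}

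\section{Introduction}

Given a transformation of a surface, one expects infinitely many of its orbits to join two given curves, because the iterates of the first curve keep crossing the second. A visit to a third curve is one condition too many. P.~Corvaja and U.~Zannier \cite{CZ} met this situation in elliptical billiards, where the three curves consist of the shots through two balls and through a hole, and they were led to the following problem.

\medskip
\noindent{\bf Question}. {\it Let a finitely generated commutative semigroup of rational maps act on an algebraic surface. For which triples of curves do infinitely many orbits meet all three?}
\medskip

They solved it for their billiard configuration and for three lines under a linear automorphism of $\P_2$. They also asked whether a single statement covers both the Question and the dynamical Mordell--Lang conjecture, as the Zilber--Pink conjecture covers the classical Mordell--Lang theorem.

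\medskip
{\tt The aim of this paper}. In the two cases of \cite{CZ} the entropy is zero, and the proofs rest on a group law. We treat the polynomial automorphisms of the plane of positive entropy, for which there is no such structure. For these maps we answer the Question, we formulate the general statement, and we prove it in a wide range of cases, though not in full.

\medskip
{\tt Earlier work}. D.~Avaro \cite{Av} has studied the Question for $\Z^2$ acting by translations. Related recurrence problems, for actions of algebraic groups and for maps in one variable, are treated by S.~Yang and X.~Zhong \cite{YZ} and by G.-R.~Zhang \cite{Zg}. For maps acting coordinatewise on $\P_1^N$, D.~Ghioca and K.~Nguyen \cite{GN} proposed a dynamical Zilber--Pink conjecture and proved cases of it, and with H.~Ye \cite{GNY} they proved a Bogomolov theorem.

The closest result to ours is the recent theorem of T.~Gauthier and Y.~Zhang \cite{GZ}, conjectured by R.~Dujardin and C.~Favre \cite{DF}: a plane curve containing infinitely many periodic points of a H\'enon map is the fixed curve of a reversing involution. This is the case $N=1$ of Conjecture \ref{C.ZP} below. Over number fields they also treat points of small height on a plane curve; over such fields this gives another route to the presence of a mirror in Theorem \ref{T.three}.

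\subsection{Main statements}

{\tt The setting}. Varieties and curves are irreducible and, unless otherwise stated, complex. A {\it H\'enon map} is a composition of one or more maps
\[
(x,y)\mapsto (p(x)-ay,\ x),\qquad a\ne 0,\quad \deg p\ge 2 .
\]
Its degree $d$ is the product of the degrees of the factors. Every polynomial automorphism of $\A^2$ of positive entropy is conjugate to a H\'enon map \cite{FM}. For such a map $f$ we put
\[
\GG=\{\sigma\in{\rm Aut}(\A^2):\ \sigma f^m\sigma^{-1}=f^{\pm m}\ \text{for some } m\ge 1\},
\]
and we call the sign in the exponent the {\it sign} of $\sigma$. The group $\GG$ contains $\langle f\rangle$ with finite index. A {\it mirror} is a curve fixed pointwise by an element $\ne1$ of $\GG$; this element is then an involution of sign $-1$. For instance, the diagonal is a mirror for $(p(x)-y,x)$. There are no mirrors if the Jacobian of $f$ is not a root of unity.

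Here is the answer to the Question.

\begin{thm}\label{T.three}
Let $\Gamma$ be a commutative group of birational maps of the plane containing a H\'enon map $f$, and let $C_1,C_2,C_3\subset\A^2$ be curves in distinct $\Gamma$-orbits. If infinitely many $\Gamma$-orbits of points meet all three curves, then one of the following holds.
\begin{enumerate}
\item[(i)] After renumbering the curves and moving them by elements of $\Gamma$, the curve $C_1$ is the mirror of an involution $\rho\in\GG$, and $C_3=\rho(C_2)$.
\item[(ii)] The three curves are mirrors.
\end{enumerate}
\end{thm}

We shall see that $\Gamma$ is automatically contained in $\GG$. Neither exception can be omitted, and (i) always gives infinitely many orbits (see \S\ref{S.final}).

\medskip
We pass to the general statement. Let $V\subset(\A^2)^N$ be a subvariety, possibly a point, with coordinates $z_1,\dots,z_N:V\to\A^2$. Put $z_i$ and $z_j$ in the same {\it class} if $z_j=\sigma\circ z_i$ for some $\sigma\in\GG$. Give $z_i$ {\it weight} $0$ if it is constant with periodic value, weight $1$ if this is not so but its image lies on a mirror, and weight $2$ otherwise. The weight depends only on the class, and we define the {\it rank} $\rk V$ as the sum of the weights of the classes.

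If one coordinate in each class moves freely in its periodic point, mirror or plane, and the others follow it, we obtain a {\it special} subvariety of dimension $\rk V$ containing $V$. So the rank corresponds, in a torus, to the dimension of the smallest torsion coset containing a variety. We call a point $P\in V$ {\it unlikely} if
\[
\rk P<\rk V-\dim V .
\]
The analogue of Pink's form of the Zilber--Pink conjecture is then the following.

\begin{conj}\label{C.ZP}
The unlikely points are not Zariski dense in $V$.
\end{conj}

Points with periodic coordinates have rank $0$, and for them this is the dynamical Manin--Mumford problem. For $V=\{q\}\times W$ it governs the points $(f^{m_1}(q_1),\dots,f^{m_l}(q_l))$ on $W$, which is the dynamical Mordell--Lang problem in any rank. For $V\subset C_1\times C_2\times C_3$ it governs the Question.

Write $V_I$ for the closure of the projection of $V$ to the factors with index in $I$. We say that $V$ is {\it non-degenerate} if $\dim V_I=\min(\dim V,\rk V_I)$ for every $I$. For example, the image of any variety under a general linear automorphism of $\A^{2N}$ is non-degenerate. Heights will refer to a finitely generated field $K\subset\C$ over which the data are defined (see \S\ref{SS.heights}).

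\begin{thm}\label{T.ZP}
Conjecture \ref{C.ZP} holds in each of the following cases:
\begin{enumerate}
\item[(a)] $\dim V\le 3$;
\item[(b)] $\rk V-\dim V\le 2$;
\item[(c)] at most one of the maps $z_i:V\to\A^2$ is dominant;
\item[(d)] $V$ is non-degenerate.
\end{enumerate}
In particular it holds for all $V$ when $N\le 3$. Moreover, for an arbitrary $V$, no set of unlikely points of $V(\overline K)$ of bounded height is Zariski dense.
\end{thm}

For comparison, in tori the case of curves is Maurin's theorem \cite{Ma}, that of codimension two is due to Bombieri, Masser and Zannier \cite{BMZ}, and the non-degenerate case rests on Habegger's bounded height theorem \cite{Ha}. A proof of the whole conjecture for abelian varieties over $\overline\Q$ is given in the preprint \cite{OAI}. We use none of these results.

\medskip
Theorem \ref{T.ZP} depends on a Bogomolov theorem for the {\it forward} canonical height $h_f^+=\lim d^{-n}h\circ f^n$. This height is not comparable with a Weil height: it tends to zero along every backward orbit. A {\it marking} of a variety $V$ is a pair $(z,f)$ of a morphism $z:V\to\A^2$ and a H\'enon map $f$. Two markings $(z,f)$, $(z',f')$ are {\it linked} if $z'=\sigma\circ z$ for some $\sigma\in{\rm Aut}(\A^2)$ such that $\sigma f^m=f'^m\sigma$ for some $m\ge1$.

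\begin{thm}\label{T.small}
Let $V$ be a variety of dimension at most $r$ with markings $(z_0,f_0),\dots,(z_r,f_r)$, all defined over $K$, the $f_i$ having the same degree. Suppose that for every $\epsilon>0$ the points $P\in V(\overline K)$ with
\[
h^+_{f_i}(z_i(P))<\epsilon\qquad (i=0,\dots,r)
\]
are Zariski dense. Then either two of the markings are linked, or some $z_i$ is constant with $f_i$-periodic value.
\end{thm}

{\tt On the proofs}. A relation $z'=f^m(z)$ with $m$ large makes the forward height of $z$ and the backward height of $z'$ small compared with the height of $(z,z')$. (In one variable this observation is used by Hsia and Tucker \cite{HT}.) In this way an unlikely point has more than $\dim V$ small heights. To bound its total height we use Siu's criterion, following Habegger \cite{Ha}.

For Theorem \ref{T.small} we map $V$ to $\A^{r+1}$ by the first coordinates of the $f_i^n\circ z_i$. The small points force the equation of the image to have height comparable with its degree. So its Ronkin function is almost piecewise linear at every place. If the $z_i$ have a common pole, this gives a linear relation among the differentials of the Green functions. If they have none, it makes the jets of $f_0^n\circ z_0$ at some point bounded at almost all places; since $f_0$ is invertible, $z_0$ is then periodic.

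Relations among the differentials are excluded by Mahler's method. This method was applied to B\"ottcher coordinates by Nguyen \cite{Ng} and J.~Xie \cite{Xi}, and Xie's criterion over the function field of a curve is the last step in \cite{GZ}. We need a version for linear systems, in the spirit of the lifting theorems of Adamczewski and Faverjon \cite{AF}, and we prove it directly. Equidistribution theorems are not used.

\section{Preliminaries and auxiliary results}

\subsection{Heights}\label{SS.heights}
Let $K$ be a finite extension of $\Q(T_1,\dots,T_b)$, the $T_j$ being algebraically independent. We use an instance of Moriwaki's heights \cite{Mo}, \cite{CM}. For $b=0$ it is the Weil height, and the reader may keep this case in mind.

The places of $\Q(T)$ form a measure space with three parts. The archimedean places are the evaluations at those points of the torus $|T_1|=\dots=|T_b|=2$ whose coordinates are algebraically independent; they carry the Haar probability measure. Each prime $p$ gives the $p$-adic Gauss norm, with mass $1$. Each non-constant irreducible $\pi\in\Z[T]$, up to sign, gives $e^{-{\rm ord}_\pi}$; its mass is the mean of $\log|\pi|$ on the torus, which is at least $\deg\pi\cdot\log 2$. In a finite extension, the mass of a place is shared among its extensions in proportion to the local degrees. Note that {\it each non-archimedean place is discrete and has positive mass}.

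The product formula $\int\log|a|_v\,\dd v=0$ holds for $a\ne0$. So $h(z)=\int\log^+\|z\|_v\,\dd v$, with the sup norm, is a height on $\overline K$-points with the usual functorial properties. Northcott's theorem also holds, since a bound for the above mean bounds the degree and the coefficients of a polynomial in $\Z[T]$. In particular, nonzero elements of height zero are roots of unity. We shall enlarge $K$ by finite extensions when convenient.

\subsection{Green functions and the point at infinity}
Let $f$ be a H\'enon map of degree $d$. If $\iota(x,y)=(y,x)$, then $\iota f^{-1}\iota$ is also a H\'enon map of degree $d$. Over a field with an absolute value $v$, the Green functions $G_v^\pm=\lim d^{-n}\log^+\|f^{\pm n}\|_v$ satisfy (see \cite{BS}, \cite{HO}, \cite{Ka})
\begin{equation}\label{E.green}
G_v^\pm\circ f=d^{\pm1}G_v^\pm,\qquad \big|\max(G_v^+(z),G_v^-(z))-\log^+\|z\|_v\big|\le c_v .
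\end{equation}
Where $G_v^+>0$ we have $G_v^+=\lim d^{-n}\log|x\circ f^n|_v$. Over $\C$ the set $\{G^+>0\}$ is open, $G^+$ is pluriharmonic on it, and this convergence is locally uniform.

For $c_v$ one may take a fixed multiple of $\epsilon_v+\sum|\log|a|_v|$, where $a$ runs over the nonzero coefficients of the factors of $f$, and $\epsilon_v$ is $1$ or $0$ according as $v$ is archimedean or not. Hence $c_v$ is integrable, and $h^\pm=\int G_v^\pm\,\dd v=\lim d^{-n}h\circ f^{\pm n}$ satisfy
\begin{equation}\label{E.heights}
h^\pm\circ f=d^{\pm1}h^\pm,\qquad \max(h^+,h^-)-O(1)\le h\le h^++h^-+O(1).
\end{equation}
By Northcott's theorem, each of $h^+,h^-$ vanishes exactly at the periodic points.

Put $s=1/x$, $t=y/x$, and let $\infty_+\in\P_2$ be the point $s=t=0$. The first component of $f$ is $\kappa x^d$ plus terms of lower degree, with $\kappa\ne0$, and the second has degree $<d$. Therefore
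\begin{equation}\label{E.local}
s\circ f=\frac{s^d}{\kappa+s\,g_1(s,t)},\qquad t\circ f=\frac{s\,g_2(s,t)}{\kappa+s\,g_1(s,t)},
\end{equation}
with polynomials $g_1,g_2$. For small $\epsilon$ the region $|s|<\epsilon$, $|t|<1$ is mapped into itself. Over $\C$ we have on this region
\[
G^+=-\log|s|+\sum_{n\ge0}d^{-n-1}\log|\kappa+sg_1|\circ f^n .
\]
So the form $\omega=2\,\partial G^+$ equals $-\dd s/s$ plus a form holomorphic at $\infty_+$. Since $\dd s=-s^2\dd x$ and $\dd t=s\,\dd y-st\,\dd x$, we can write $\omega=A\,\dd x+B\,\dd y$ with $A,B$ convergent power series in $s,t$. From \eqref{E.green} we get
\begin{equation}\label{E.mahler}
(A\circ f,\ B\circ f)=d\cdot(A,B)\,(Df)^{-1},\qquad Df\in{\rm GL}_2(\C[x,y]).
\end{equation}

\begin{lem}\label{L.pole}
Consider an absolute value which is trivial on a field of definition of $f$. If $G^+(z)>G^-(z)$, then $|s(z)|<1$ and $|t(z)|<1$. If the absolute value is discrete and $\|z\|>1$, this applies to $f^n(z)$ for all large $n$.
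\end{lem}

\begin{proof}
Here $c_v=0$, so $G^+(z)>G^-(z)$ gives $\log\|z\|=G^+(z)>0$. If we had $|y|\ge|x|$, the formula for $f^{-1}$ would give $G^-(z)=\log|y|=\log\|z\|$. This proves the first assertion. Now let $\|z\|>1$. If $G^+(z)=0$, the positive numbers $\log\|f^n(z)\|=d^{-n}G^-(z)$ tend to $0$, against discreteness. So $G^+(z)>0$, and \eqref{E.green} concludes.
\end{proof}

\subsection{Auxiliary results}
We collect the other theorems that we quote.

\begin{thm}\label{T.henon}
Let $f$ be a complex H\'enon map.
\begin{enumerate}
\item[(i)] {\rm (\cite{BS}, \cite{BLS})} No curve in $\A^2$ is periodic, and the periodic points are Zariski dense.
\item[(ii)] {\rm (Lamy \cite[\S4]{La})} The subgroup $\langle f\rangle$ has finite index in $\GG$.
\item[(iii)] {\rm (Brunella \cite{Br})} The map $f$ preserves no algebraic foliation.
\end{enumerate}
\end{thm}

\begin{thm}[Bell \cite{Be}]\label{T.bell}
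Let $\phi$ be an automorphism of a complex affine variety, $q$ a point and $W$ a subvariety. Then $\{n\ge0:\phi^n(q)\in W\}$ is the union of a finite set and finitely many arithmetic progressions. In particular, if these points $\phi^n(q)$ are dense in $W$ and $\dim W>0$, then $W$ is periodic.
\end{thm}

\begin{thm}[Siu, see {\cite[Thm.~2.2.15]{Laz}}]\label{T.siu}
If $L,H$ are nef divisors on a projective variety of dimension $r$ and $L^r>r\,L^{r-1}\cdot H$, then $L-H$ is big.
\end{thm}

\begin{thm}[Rado \cite{Ra}]\label{T.rado}
Let $E_1,\dots,E_k$ be finite sets of vectors such that, for every $l$, any $l$ of these sets span a space of dimension $\ge l$. Then there are linearly independent vectors $e_i\in E_i$.
\end{thm}

\subsection{Symmetries and periodic subvarieties}
By Theorem \ref{T.henon}(ii), $\GG$ has only finitely many elements of bounded degree. It is countable and stable under ${\rm Aut}(\C/K)$, so its elements are defined over $\overline K$.

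\begin{lem}\label{L.sym}
\begin{enumerate}
\item[(i)] An element $\ne1$ of sign $+1$ fixes only finitely many points, all periodic. The stabilizer in $\GG$ of a non-periodic point is trivial or is generated by an involution of sign $-1$, and such a point lies on at most one mirror.
\item[(ii)] The mirrors, and the isolated fixed points of elements of sign $-1$, form finitely many $\langle f\rangle$-orbits.
\item[(iii)] On a given mirror, each of $h^+,h^-$ is at most a constant times the other.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The fixed locus of an element of sign $+1$ is invariant under an iterate of $f$, so Theorem \ref{T.henon}(i) applies. Hence the sign is injective on the stabilizer of a non-periodic point. The last assertion holds because the fixed locus of an involution is smooth.

(ii) The elements of sign $-1$ are the $\tau f^m$, with $\tau$ in a finite set. If $\tau f^l\tau^{-1}=f^{-l}$, then $f^l(\tau f^m)f^{-l}=\tau f^{m-2l}$. So they form finitely many classes under conjugation by $\langle f\rangle$.

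(iii) If $\rho(z)=z$ and $\rho f^l=f^{-l}\rho$, then $h(f^{\mp ln}(z))\le\deg\rho\cdot h(f^{\pm ln}(z))+O(1)$. Divide by $d^{ln}$ and let $n\to\infty$.
\end{proof}

The next lemma is proved in \cite[\S2]{GZ} for the pair $(f,f^{-1})$, and we follow the same idea.

\begin{lem}\label{L.periodic}
Let $\ff=(f_1,\dots,f_k)$ be a product of H\'enon maps, acting on $\A^{2k}$.
\begin{enumerate}
\item[(i)] No hypersurface is periodic.
\item[(ii)] If an iterate of $\ff$ extends to an automorphism of a finite extension of $\C(\A^{2k})$, the extension is trivial.
\item[(iii)] On a periodic subvariety $W\ne\A^{2k}$, either some coordinate $z_i$ is constant, or two of the markings $(z_i,f_i)$ are linked.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Say that the equation involves $z_1$. Giving $z_2,\dots,z_k$ suitable periodic values, we get a periodic curve for $f_1$.

(ii) The branch divisor in $\A^{2k}$ is periodic, hence empty. By purity of the branch locus the cover is \'etale, hence trivial.

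(iii) After projecting to a minimal set of factors, we may assume that $W$ dominates every product of $k-1$ factors. If $k=1$, then $W$ is a point. Otherwise $\dim W=2k-2$ by (i), and by (ii) $W$ is the graph of a rational map $z_k=\Psi(z_1,\dots,z_{k-1})$. The polar locus of $\Psi$ is periodic, so $\Psi$ is polynomial. The same holds with $z_1$ in place of $z_k$. Hence $\Psi(\cdot,z_2,\dots,z_{k-1})$ is an automorphism of $\A^2$, of bounded degree. When $z_2,\dots,z_{k-1}$ are periodic, it conjugates an iterate of $f_1$ to the same iterate of $f_k$. Any two such conjugacies differ by an element of the group $\GG$ of $f_1$, so only finitely many occur. By density, $\Psi$ does not depend on $z_2,\dots,z_{k-1}$, and $z_1,z_k$ are linked.
\end{proof}

\section{Proofs of the results in arbitrary dimension}

In this section all H\'enon maps have degree $d$. For a marking $(z_i,f_i)$ of $V$, often denoted just by $z_i$, we put
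\[
X_{i,n}=x\circ f_i^n\circ z_i,\qquad G_i=G^+_{f_i}\circ z_i,\qquad h_i=h^+_{f_i}\circ z_i .
\]
A family of markings is {\it free} if, for every $l$, any $l$ of them generate a subfield of $\C(V)$ of transcendence degree $\ge l$. It has a {\it common pole} if all the $z_i$ have a pole along one prime divisor of some smooth birational model of $V$.

By Theorem \ref{T.rado}, applied to differentials, in a free family we can choose one component of each $z_i$ so that these components are algebraically independent. Extending to $\C(V)$ the valuation $-\deg$ on the field which they generate, we see that {\it a free family has a common pole}. Note also that linked markings generate the same subfield of $\C(V)$.

\subsection{Independence of the Green functions}
Let $\ff=(f_1,\dots,f_k)$ and $u=(s_1,t_1,\dots,s_k,t_k)$. Let $\OO$ be the ring of convergent power series in $u$, with maximal ideal $\mm$, and let $\Omega$ be an algebraic closure of its fraction field. Consider the row vector
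\[
\Phi=(1,A_1,B_1)\otimes\dots\otimes(1,A_k,B_k)\in\OO^{3^k},
\]
where $A_i,B_i$ are the series attached to $f_i$, in the variables $s_i,t_i$. By \eqref{E.mahler} we have $\Phi\circ\ff=\Phi M$, where the entries of $M$ and $M^{-1}$ are polynomials in the $x_i,y_i$.

\begin{lem}\label{L.functions}
The entries of $\Phi$ are linearly independent over the algebraic closure $\overline{\C(u)}\subset\Omega$.
\end{lem}

\begin{proof}
First let $k=1$, and put $L=\overline{\C(x,y)}$. By \eqref{E.mahler}, composition with $f$ is an automorphism of $\C(x,y,A,B)$. Extend it to an automorphism $\theta$ of the algebraic closure of this field; then $\theta(L)=L$. For $\xi\in L^2$ put $\omega(\xi)=A\xi_1+B\xi_2$ and $\xi^*=(Df)^{-1}\theta(\xi)$, so that $\theta(\omega(\xi))=d\cdot\omega(\xi^*)$.

If the lemma fails, the space $\Xi=\{\xi\in L^2:\omega(\xi)\in L\}$ is nonzero. Then either $\Xi$ or, if $\Xi=L^2$, the kernel of $\omega$ is a line stable under $\xi\mapsto\xi^*$. The slope of this line generates a finite extension of $\C(x,y)$ preserved by $\theta$. By Lemma \ref{L.periodic}(ii) the slope is rational. So $f$ preserves an algebraic foliation, against Theorem \ref{T.henon}(iii).

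In general, the fields $E_i=\C(s_i,t_i,A_i,B_i)$ are algebraically independent over $\C$. Let $L_i$ be the algebraic closure of the field generated by $s_i,t_i$ and the $E_j$, $j\ne i$. The fields $\overline{E_i}$ and $L_i$ are algebraically independent over the algebraically closed field $\overline{\C(s_i,t_i)}$, hence linearly disjoint over it. So $1,A_i,B_i$ are linearly independent over $L_i$. We conclude by applying this for one $i$ after the other.
\end{proof}

The independence survives restriction to a curve.

\begin{prop}\label{P.mahler}
Let $C$ be a smooth projective curve and $w\in C$. Let $z_1,\dots,z_k$ be pairwise unlinked markings of an open subset of $C$, with $z_i(w)=\infty_+$ for all $i$. Then the entries of $\Phi(z_1,\dots,z_k)$, which are holomorphic germs at $w$, are linearly independent over $\C(C)$.
\end{prop}

\begin{proof}
Put $z^{(n)}=\ff^n\circ(z_1,\dots,z_k)$ and $u^{(n)}=u(z^{(n)})$. Suppose that $\Phi(z^{(0)})\tau_0=0$ for a nonzero column vector $\tau_0$ over $\C(C)$. Setting $\tau_{n+1}=M(z^{(n)})^{-1}\tau_n$, we get
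\begin{equation}\label{E.relation}
\Phi(z^{(n)})\,\tau_n=0\qquad(n\ge0).
\end{equation}
There is a constant $c$ such that the degrees of all the entries of $u^{(n)}$ and $\tau_n$ add up to at most $cd^n$. By \eqref{E.local}, the entries of $u^{(n)}$ vanish at $w$ to order at least $d^{n-1}$.

The closure $Z\subset\A^{2k}$ of the union of the curves $z^{(n)}(C)$ satisfies $\ff(Z)\subset Z$. Since $\ff$ is invertible, $\ff(Z)=Z$, so the components of $Z$ are periodic. By Lemma \ref{L.periodic}(iii), $Z=\A^{2k}$. Now consider the curves $C_n\subset\A^{2k}\times\P_{3^k-1}$ parametrized by $(u^{(n)},[\tau_n])$. The closure of their union has a component $W$ which dominates $\A^{2k}$, and the $C_n$ contained in $W$ are dense in $W$. Let $S=\bigoplus_j S_j$ be the coordinate ring of $W$, a quotient of $\C[u][\tau]$ graded by the degree in $\tau$. Let $H(j)$ be the rank of the $\C[u]$-module $S_j$. For large $j$ it is a nonzero polynomial in $j$, so $H(j-1)/H(j)\to1$.

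The linear form $\ell=\Phi\tau$ is not a zero divisor in $S\otimes_{\C[u]}\Omega$. Indeed, this ring is reduced, and its minimal primes correspond to the geometric components of the generic fibre of $W$. Each of these has a point over $\overline{\C(u)}$, and at this point $\ell\ne0$ by Lemma \ref{L.functions}. Therefore the finite $\OO$-module
\[
\mathcal N_j=(S_j\otimes\OO)\,/\,\ell\,(S_{j-1}\otimes\OO)
\]
has rank $H(j)-H(j-1)$.

Fix an integer $\mu>2cd$, and then $j$ such that $H(j)>\mu^{2k}(H(j)-H(j-1))$. By the Hilbert--Samuel theorem, as $D\to\infty$,
\[
\dim_\C\mathcal N_j/\mm^{\mu D}\mathcal N_j=(H(j)-H(j-1))\frac{(\mu D)^{2k}}{(2k)!}+O(D^{2k-1}).
\]
The elements of $S_j$ represented by polynomials of degree $\le D$ in $u$ form a space of dimension at least $H(j)D^{2k}/(2k)!$. So for some $D\ge j$ there is such a polynomial $Q(u,\tau)$ which is nonzero in $S_j$ and whose image lies in $\mm^{\mu D}\mathcal N_j$.

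Let $C_n\subset W$. By \eqref{E.relation}, the rational function $Q(u^{(n)},\tau_n)$ vanishes at $w$ to order at least $\mu Dd^{n-1}-cjd^n>cDd^n$. Its degree is at most $cDd^n$, so it is zero. By density $Q$ vanishes on $W$, a contradiction.
\end{proof}

\begin{cor}\label{C.forms}
Let $z_1,\dots,z_k$ be pairwise unlinked markings of $V$ with a common pole. There is a nonempty connected open set $U$ of smooth points of $V(\C)$ on which all the $G_i$ are positive, and on which the holomorphic forms $\omega_i=2\,\partial G_i$ have the following properties.
\begin{enumerate}
\item[(i)] They are linearly independent over $\C$.
\item[(ii)] If $(z_i)_{i\in J}$ is free, then $\bigwedge_{i\in J}\omega_i$ is not identically zero.
\end{enumerate}
\end{cor}

\begin{proof}
Replacing each $z_i$ by $f_i^n\circ z_i$ multiplies $G_i$ by $d^n$. So by Lemma \ref{L.pole} we may assume that all the $z_i$, as maps to $\P_2$, send the common polar divisor to $\infty_+$. Let $w$ be a general point of the divisor, and let $U$ be a small ball around $w$ minus a suitable proper Zariski closed set. On $U$ we have $\omega_i=A_i(z_i)\,\dd x(z_i)+B_i(z_i)\,\dd y(z_i)$.

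Suppose that (i) or (ii) fails. Expanding in a basis of rational forms, we get a linear relation over $\C(V)$ among the entries of $\Phi(z_1,\dots,z_k)$. We can take it nontrivial: in case (i) because no $z_i$ is constant, in case (ii) by Theorem \ref{T.rado}. Restrict it to an algebraic curve through $w$ and through a very general point of $V$. It stays nontrivial. The markings stay unlinked, since there are only countably many conjugacies to avoid. This contradicts Proposition \ref{P.mahler}, applied to the normalization of the curve.
\end{proof}

\subsection{A height inequality}
Let $V$ be affine of dimension $r\ge1$, embedded so that the components of the markings are among the coordinates. Then $X_{i,n}$ is a polynomial of degree $d^n$. By B\'ezout's theorem, a map $V\to\A^r$ given by polynomials of degrees $e_1,\dots,e_r$ has degree at most $e_1\cdots e_r\deg V$; we give degree $0$ to a map which is not dominant. Constants implied by $\ll$ and $\gg$ do not depend on $n$.

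\begin{prop}\label{P.height}
Let $z_1,\dots,z_r$ be a free family of pairwise unlinked markings of $V$, and put $\pi_n=(X_{1,n},\dots,X_{r,n}):V\to\A^r$. Then $\deg\pi_n\gg d^{nr}$ for large $n$. Moreover
\[
h\ll 1+h_1+\dots+h_r
\]
on the $\overline K$-points of a dense Zariski open subset of $V$.
\end{prop}

\begin{proof}
Take a relatively compact ball $U'$ in the set $U$ of Corollary \ref{C.forms}. On $U'$ we have $d^{-n}\dd\log X_{i,n}\to\omega_i$ uniformly, and $0\le\log|X_{i,n}|\ll d^n$ for large $n$. Let ${\rm vol}$ be an invariant volume form on $(\C^*)^r$. Then $\pi_n(U')$ has volume $\ll d^{nr}$, whereas by Corollary \ref{C.forms}(ii)
\begin{equation}\label{E.volume}
\int_{U'}\pi_n^*{\rm vol}\gg d^{2nr}.
\end{equation}
This gives the first assertion.

Take a smooth projective model of $V$ on which the $X_{i,n}$ are morphisms to $\P_1$ and which maps onto the projective closure of $V$. Let $L=\sum_i X_{i,n}^*(\infty)$, and let $H$ be the pull-back of a hyperplane. Then $L^r=r!\deg\pi_n\gg d^{nr}$, and $L^{r-1}\cdot H\ll d^{n(r-1)}$ by B\'ezout's theorem. By Theorem \ref{T.siu} we can fix $n$, with $d^n\ge2r$, such that $L-H$ is big. On a dense open set we then have, by \eqref{E.heights},
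\[
h\le\sum_i h(X_{i,n})+O(1)\le d^n\sum_i h_i+rd^{-n}h+O(1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T.small}}
The given family is not free. Replace it by a minimal subfamily which is not free, changing $r$ accordingly, and replace $V$ by the closure of its image under $(z_0,\dots,z_r)$. Now any $r$ of the markings are free, and $\dim V=r$. If $r=0$, then $z_0$ is a point with $h_0=0$, hence periodic. So we assume that $r\ge1$ and that the markings are pairwise unlinked, and we seek a contradiction. Note that no $z_i$ is constant.

\subsubsection{A sequence of hypersurfaces}
For large $n$, the image of
\[
\Pi_n=(X_{0,n},\dots,X_{r,n}):V\to\A^{r+1}
\]
is dense in a hypersurface, by Proposition \ref{P.height}. Let $F_n\in K[X_0,\dots,X_r]$ be its irreducible equation, raised to the degree of $V$ over the image. The degree of $F_n$ in $X_i$ is the degree of the map obtained from $\Pi_n$ by omitting $X_{i,n}$. So it is $\ll d^{nr}$.

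For a polynomial $F\ne0$, let $M_v(F)$ be its Mahler measure if $v$ is archimedean and its Gauss norm otherwise. Put $m(F)=\int\log M_v(F)\,\dd v$. If $c$ is the coefficient at a vertex of the Newton polytope, then $M_v(F)\ge|c|_v$, by Jensen's formula in the archimedean case. In particular $m(F)\ge0$. The next lemma is a form of S.~Zhang's inequality \cite{Zs}; we include a proof valid over $K$.

\begin{lem}\label{L.equation}
We have $m(F_n)\ll d^{nr}$.
\end{lem}

\begin{proof}
By the hypothesis and Proposition \ref{P.height}, the points with $h\ll1$ and with $h_i<d^{-n}$ for all $i$ are dense in $V$. At these points $h(X_{i,n})\ll1$, by \eqref{E.heights}. Let $Q$ be the irreducible equation and $D$ its largest partial degree. It suffices to show that $m(Q)\ll D$.

In the space of polynomials with all partial degrees $<2D$, let $E$ be the subspace of multiples of $Q$. Then $\dim E\ge D^{r+1}$. Let $h(E)$ be the height of its Pl\"ucker vector, with Euclidean norms at the archimedean places. The annihilator of $E$ has the same height. It is spanned by the evaluations at the images of the above points, and each of these has height $\ll D$. By Hadamard's inequality, $h(E)\ll D^{r+2}$.

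It remains to check that $h(E)\ge\dim E\cdot m(Q)$. Take the basis of $E$ formed by the products of $Q$ with monomials. At a non-archimedean place its exterior product has norm $M_v(Q)^{\dim E}$, by Gauss's lemma. At an archimedean place the square of the norm is the determinant of the form $g\mapsto\int|gQ|^2$ on the span of these monomials, the integral being the mean over the unit torus. Diagonalize this form in an orthonormal basis $(g_j)$. On the torus $\sum_j|g_j|^2=\dim E$. So, by concavity of the logarithm,
\[
\sum_j\log\int|g_j|^2|Q|^2\ \ge\ \sum_j\int|g_j|^2\log|Q|^2=2\dim E\cdot\log M_v(Q).\qedhere
\]
\end{proof}

For $a\in\R^{r+1}$ consider the {\it Ronkin function}
\[
R_{n,v}(a)=\log M_v\big(F_n(e^{a_0}X_0,\dots,e^{a_r}X_r)\big),
\]
which for non-archimedean $v$ means the logarithm of the Gauss norm with radii $e^{a_i}$. It is convex (see \cite{PR}). Let $\psi_n(a)$ be the maximum of $\langle\nu,a\rangle$ over the Newton polytope of $F_n$. The function $R_{n,v}-\psi_n$ is bounded above, so by convexity $R_{n,v}(a)\le R_{n,v}(0)+\psi_n(a)$. If $c$ is the coefficient at a vertex where the maximum $\psi_n(a)$ is attained, then $R_{n,v}(a)\ge\log|c|_v+\psi_n(a)$. By the product formula and Lemma \ref{L.equation} we obtain, uniformly in $a$,
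\begin{equation}\label{E.defect}
\Delta_{n,v}(a):=R_{n,v}(0)+\psi_n(a)-R_{n,v}(a)\ge0,\qquad\int\Delta_{n,v}(a)\,\dd v\le m(F_n)\ll d^{nr}.
\end{equation}

\subsubsection{The case when $z_0,\dots,z_r$ have a common pole}
By \eqref{E.defect} and Fatou's lemma, there is an archimedean place $v$ such that, for every positive integer $\beta$,
\begin{equation}\label{E.fatou}
\liminf_{n\to\infty}\ d^{-n(2r+1)}\int_{\|a\|\le\beta d^n}\Delta_{n,v}(a)\,\dd a<\infty .
\end{equation}
We embed $K$ in $\C$ by $v$. This embedding extends to an automorphism of $\C$, so the algebraic assumptions on the markings are unchanged. Take $U$ as in Corollary \ref{C.forms}, and a relatively compact ball $U'\subset U$ on which $\omega_1\wedge\dots\wedge\omega_r$ has no zeros.

On $(\C^*)^{r+1}$ write $\zeta_j=\log X_j$ and $a_j={\rm Re}\,\zeta_j$, and put
\[
\eta=\sum_{j=0}^r(-1)^ja_j\,\dd\zeta_0\wedge\dots\wedge\widehat{\dd\zeta_j}\wedge\dots\wedge\dd\zeta_r,\qquad|\eta|^2=i^{r^2}\eta\wedge\overline\eta .
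\]
Then $\dd\zeta_j\wedge\eta=a_j\,\dd\zeta_0\wedge\dots\wedge\dd\zeta_r$. So, for a function or distribution $\varphi$, the current $i\partial\overline\partial\varphi\wedge|\eta|^2$ is a positive constant times $\sum_{j,l}a_ja_l\,(\partial^2\varphi/\partial\zeta_j\partial\overline\zeta_l)\,{\rm vol}$. Take $\varphi=\log|F_n|$, apply the Poincar\'e--Lelong formula, and integrate over the arguments of the $X_j$. For any test function $\chi(a)$ we find
\begin{equation}\label{E.lelong}
\int_{V(\C)}\Pi_n^*(\chi|\eta|^2)=c_r\int R_{n,v}\cdot\mathcal D\chi\,\dd a,\qquad\mathcal D\chi=\sum_{j,l}\frac{\partial^2(a_ja_l\chi)}{\partial a_j\partial a_l},
\end{equation}
where $c_r>0$ depends only on $r$. The adjoint of $\mathcal D$ is $\mathcal E^2-\mathcal E$, where $\mathcal E=\sum a_j\partial/\partial a_j$. It kills the constants, and also $\psi_n$, which is positively homogeneous of degree $1$. Hence we may replace $R_{n,v}$ by $-\Delta_{n,v}$ in \eqref{E.lelong}.

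Choose $\chi\ge0$ equal to $1$ near the closure of $(G_0,\dots,G_r)(U')$, and apply \eqref{E.lelong} to $\chi_n(a)=\chi(a/d^n)$. The functions $\mathcal D\chi_n(a)=(\mathcal D\chi)(a/d^n)$ are uniformly bounded. So by \eqref{E.fatou} the right side is $\ll d^{n(2r+1)}$ for infinitely many $n$. The left side is at least
\[
d^{n(2r+2)}\Big(\int_{U'}|\eta_\infty|^2+o(1)\Big),\qquad\eta_\infty=\sum_{j=0}^r(-1)^jG_j\,\omega_0\wedge\dots\wedge\widehat{\omega_j}\wedge\dots\wedge\omega_r .
\]
Therefore $\eta_\infty=0$ on $U'$.

Write $\omega_0=\sum_{j\ge1}\lambda_j\omega_j$ with $\lambda_j$ holomorphic on $U'$. The equation $\eta_\infty=0$ reads $G_0=\sum\lambda_jG_j$. Applying $\overline\partial$ and conjugating, we get $\omega_0=\sum\overline\lambda_j\omega_j$. So the $\lambda_j$ are real, hence constant. The relation among the $\omega_j$ then extends to $U$, against Corollary \ref{C.forms}(i).

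\subsubsection{The case when $z_0,\dots,z_r$ have no common pole}
We need the following lemma, whose proof we postpone.

\begin{lem}\label{L.corner}
For large $n$ there are a smooth projective model of $V$, on which all the $f_i^n\circ z_i$ are morphisms to $\P_2$, and a $\overline K$-point $o$ on it with local parameters $w_1,\dots,w_r$, having the following property. For $i=1,\dots,r$, the map $f_i^n\circ z_i$ sends $o$ to $\infty_+$, and $1/X_{i,n}$ is a unit at $o$ times a monomial $w^{\nu_i}$, where $\nu_1,\dots,\nu_r\in\Z^r$ are linearly independent.
\end{lem}

Replacing all the $z_i$ by iterates only shifts the index of $F_n$. So we may suppose that the conclusion of the lemma holds with $n=0$, and over $K$. The point $q=z_0(o)$ lies in $\A^2$, since otherwise blowing up $o$ would give a common pole.

\medskip
{\tt Claim}. {\it For almost every place $v$, each Taylor coefficient at $o$ of $f_0^n\circ z_0$ stays $v$-adically bounded as $n\to+\infty$.}
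\medskip

{\it Proof of the Claim}. The closure of $\Pi_n(V)$ in $\P_1^{r+1}$ does not contain $(\infty,\dots,\infty)$, because a divisor above that point would be a common pole. Thus $F_n$ contains the monomial in which every variable has its maximal degree. Let $c_n$ be its coefficient, and put
\[
\delta_{n,v}=R_{n,v}(0)-\log|c_n|_v\ge0,\qquad\text{so that}\quad\int\delta_{n,v}\,\dd v=m(F_n)\ll d^{nr}.
\]
Let $F_n^*(X_1,\dots,X_r)$ be the leading coefficient of $F_n$ with respect to $X_0$, and let $R^*_{n,v}$ be its Ronkin function. For $b\in\R_{\ge0}^r$ we have $R^*_{n,v}(b)\ge\log|c_n|_v+\psi_n(0,b)$. Hence
\begin{equation}\label{E.jensen}
R_{n,v}(0,b)-R^*_{n,v}(b)\le\delta_{n,v}.
\end{equation}
Note that $F_n/F_n^*$ is the characteristic polynomial of $X_{0,n}$ for the field extension given by $\pi_n=(X_{1,n},\dots,X_{r,n})$.

{\it Archimedean places}. By Fatou's lemma we may assume that $\liminf d^{-nr}\delta_{n,v}<\infty$. By Jensen's formula, the left side of \eqref{E.jensen} is the mean, over the torus $|Y_i|=e^{b_i}$, of
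\[
\sum_{P\in\pi_n^{-1}(Y)}\log^+|X_{0,n}(P)| .
\]
Take a small polydisc around $o$. On it, off $w_1\cdots w_r=0$, the functions $G_1,\dots,G_r$ are positive, and $\omega_i=2\,\partial G_i$ equals $-\dd\log w^{\nu_i}$ plus a form holomorphic at $o$. So $\omega_1\wedge\dots\wedge\omega_r$ is not identically zero.

Suppose that $G_0>0$ somewhere in the polydisc. Then there is a small ball $U'\subset V(\C)$ on which, for large $n$, we have \eqref{E.volume} together with $\log|X_{0,n}|\gg d^n$ and $0\le\log|X_{i,n}|\le\beta d^n$, for some constant $\beta$. Integrating \eqref{E.jensen} over $b\in[0,\beta d^n]^r$, we get $d^n\cdot d^{2nr}\ll d^{nr}\delta_{n,v}$ for all large $n$. This contradicts the choice of $v$. So $G_0=0$ on the polydisc. By \eqref{E.green} the maps $f_0^n\circ z_0$ are uniformly bounded there, and Cauchy's inequalities apply.

{\it Non-archimedean places}. Since $v$ has positive mass, $d^{-nr}\delta_{n,v}$ is bounded. Let $\Lambda=\log|K^*|_v$, a cyclic group. Choose finitely many functions regular at $o$ which generate $K(V)$, including the $w_j$, the components of $z_0$, and the $s(z_i),t(z_i)$ for $i\ge1$. Their Taylor series converge on some $v$-adic polydisc. So for small radii $\varrho_1,\dots,\varrho_r$ the Gauss norm $|\sum a_\nu w^\nu|_\xi=\max|a_\nu|_v\varrho^\nu$ defines an absolute value $\xi$ on $K(V)$. We choose the $\log\varrho_j$ linearly independent over $\Q$ modulo $\Q\Lambda$.

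If the radii are small enough, Lemma \ref{L.corner} and \eqref{E.local} give, for $i\ge1$ and all $n$,
\[
b_i:=\log|X_{i,n}|_\xi>0,\qquad b_i\equiv-d^n\langle\nu_i,\log\varrho\rangle\pmod\Lambda .
\]
The $b_i$ are independent modulo $\Q\Lambda$, so $\xi$ restricts on $K(X_{1,n},\dots,X_{r,n})$ to the Gauss norm with radii $e^{b_i}$. The value group of this restriction has index at least $d^{nr}$ in that of $\xi$. Hence the local degree $n_\xi$ is at least $d^{nr}$. By Gauss's lemma, the left side of \eqref{E.jensen} equals $\sum n_{\xi'}\log^+|X_{0,n}|_{\xi'}$, summed over all the extensions $\xi'$ of that Gauss norm to $K(V)$. We conclude that
\[
\log^+|X_{0,n}|_\xi\le d^{-nr}\delta_{n,v},
\]
which is bounded. So $G^+_\xi(z_0)=0$, and by \eqref{E.green} the Gauss norms $\|f_0^n\circ z_0\|_\xi$ are bounded. This proves the Claim.

\medskip
For the constant term, the Claim gives $h^+_{f_0}(q)=0$. So some iterate $g$ of $f_0$ fixes $q$. The eigenvalues of $Dg(q)$ generate a subgroup of $\overline K^*$; let $e$ be the order of its torsion subgroup. For $l\ge1$, consider the finite-dimensional space of $K$-linear maps from $l$-jets of functions at $q$ to $l$-jets of functions at $o$. The operator $\mathcal T\phi=\phi\circ g^*$ acts on it, and its eigenvalues lie in that subgroup.

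By the Claim, the sequence $\mathcal T^n(z_0^*)=(g^n\circ z_0)^*$ is bounded at almost every place. So the powers of $\mathcal T$ are bounded, at these places, on the span of the sequence. On this span the eigenvalues of $\mathcal T$ therefore have height zero, and are roots of unity. Boundedness at one archimedean place shows that $\mathcal T$ is semisimple there. Hence $\mathcal T^e(z_0^*)=z_0^*$. As $e$ does not depend on $l$, we get $g^e\circ z_0=z_0$. But $g^e$ has only finitely many fixed points, so $z_0$ is constant. This is the desired contradiction.

\medskip
{\it Proof of Lemma \ref{L.corner}}. Choose $a_1,\dots,a_r\in(1,2)$ linearly independent over $\Q$. On the field $\overline K(X_{1,n},\dots,X_{r,n})$ consider the Gauss norm which is trivial on $\overline K$ and has radii $e^{a_i}$. Its extensions $\xi$ to $\overline K(V)$ have local degrees $n_\xi$ with sum $\deg\pi_n\gg d^{nr}$.

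Let $\varphi$ be a component of some $z_i$. By B\'ezout's theorem, the equation of the image of $V$ under $(\varphi,\pi_n)$, taken with multiplicity, has degree $\ll d^{n(r-1)}$ in each of the last $r$ variables. Its leading coefficient in the first variable is a nonzero polynomial, so it has norm $\ge1$. By Gauss's lemma,
\[
\sum_\xi n_\xi\log^+|\varphi|_\xi\ll d^{n(r-1)}.
\]
Hence, for large $n$, some $\xi$ satisfies $\log^+\|z_i\|_\xi<1$ for all $i$. For $i\ge1$ we then have
\[
G^-_\xi(f_i^n\circ z_i)<1<a_i\le\log\|f_i^n\circ z_i\|_\xi .
\]
By \eqref{E.green} and Lemma \ref{L.pole}, the coordinates $s,t$ of $f_i^n\circ z_i$ have $\xi$-norm $<1$.

Take a smooth projective model on which all the $f_i^n\circ z_i$ are morphisms, and on which the divisors of $X_{1,n},\dots,X_{r,n}$ lie in one divisor with simple normal crossings. Let $o$ be the centre of $\xi$. For $i\ge1$ it is sent to $\infty_+$, and $1/X_{i,n}$ is a unit times a monomial in the local equations of the components through $o$. Since the $a_i$ are independent, there are $r$ such components and the exponent vectors are independent. In particular $o$ is a closed point.

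This proves the lemma, and with it Theorem \ref{T.small}. \qed

\subsection{Proof of Theorem \ref{T.ZP}}
Suppose that the unlikely points are dense in $V$, and put $r=\dim V$; then $r\ge1$. The points of rank at most a given integer form a union of special subvarieties, which are defined over $\overline K$. So there is a sequence of unlikely points $P_k\in V(\overline K)$ which is {\it generic}, that is, it has only finitely many terms in each proper subvariety. We call such a pair $(V,(P_k))$ a {\it counterexample}. We shall pass to subsequences without mention.

We keep one coordinate in each class of $V$ and discard those of weight $0$. This projects $V$ isomorphically onto its image and preserves ranks and all our hypotheses. To a coordinate of weight $2$ we attach the two markings $(z_i,f)$ and $(\iota\circ z_i,\iota f^{-1}\iota)$, whose heights are $h^+(z_i)$ and $h^-(z_i)$. To a coordinate of weight $1$ we attach only the first. We get $\rk V$ markings, and the non-constant ones are pairwise unlinked, by the definition of classes and weights. Put $H_k=1+\sum_ih(z_i(P_k))$, and call a marking {\it small} if its height at $P_k$ is $o(H_k)$.

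\subsubsection{Counting the small markings}
We may assume that the classes of $P_k$, which we call {\it blocks}, and their weights do not depend on $k$. We show that {\it in each block the number of markings which are not small is at most the weight of the block}. In weight $0$ all the heights vanish.

In a block of positive weight write $z_i(P_k)=\tau_if^{m_{ik}}(q_k)$, where the point $q_k$ is not periodic and the $\tau_i\in\GG$ do not depend on $k$. This is possible by Theorem \ref{T.henon}(ii). In weight $1$, Lemma \ref{L.sym}(ii) lets us take all the $q_k$ on one mirror, with involution $\rho$. Using $q_k=\rho(q_k)$ and changing $\tau_i$, we can then arrange that each sequence $m_{ik}$ is zero or tends to $+\infty$. In either weight we now replace $z_i$ by $\tau_i^{-1}\circ z_i$, so that
\[
z_i(P_k)=f^{m_{ik}}(q_k),\qquad h^\pm(z_i(P_k))=d^{\pm m_{ik}}h^\pm(q_k).
\]
By genericity $m_{ik}-m_{jk}\to\pm\infty$ for $i\ne j$, and this orders the block.

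In weight $2$, all markings are small except perhaps those with heights $h^-(z_{\rm first})$ and $h^+(z_{\rm last})$. In weight $1$, the heights $h^\pm(q_k)$ are comparable by Lemma \ref{L.sym}(iii), and the only possible exception is $h^+(z_{\rm last})$. Indeed, if the last exponent tends to infinity, then $z_{\rm last}$ has weight $2$ on $V$ (again by Lemma \ref{L.sym}(iii)) and its second marking is small. If the last exponent is zero, then $z_{\rm last}(V)$ lies on the mirror and there is no second marking.

It follows that at least $\rk V-\rk P_k\ge r+1$ markings are small.

\subsubsection{Bounded height, and case {\rm (d)}}
Suppose that $H_k$ is bounded. Then the heights of the small markings tend to zero. These markings are not constant, because we discarded the periodic constants. So Theorem \ref{T.small} gives a contradiction. This proves the last assertion of the theorem, and from now on we may assume that $H_k\to\infty$.

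If $V$ is non-degenerate, any $r$ markings are free. Indeed, $l\le r$ of them involve a set $I$ of coordinates with $\rk V_I\ge l$, whence $\dim V_I\ge l$. Proposition \ref{P.height}, applied to $r$ small markings, gives $H_k\ll1+o(H_k)$. This is absurd, and (d) is proved.

\subsubsection{Cases {\rm (a)}, {\rm (b)}, {\rm (c)}}
Condition (b) implies (b$'$): $\rk P_k\le1$. Each of (a), (b$'$), (c) is inherited by projections. We take a counterexample of least dimension among those satisfying one of these three conditions.

We may assume that each ratio $h(z_i(P_k))/H_k$ converges. Call $z_i$ {\it large} if the limit is positive. By \eqref{E.heights} and Lemma \ref{L.sym}(iii), a coordinate is large exactly when one of its markings is not small. Call it {\it tilted} if it is large and also has a small marking. Let $p$ be the number of tilted coordinates, let $I$ be the set of coordinates which are not large, and put $r_0=\dim V_I$. (If $I$ is empty, $V_I$ is a point of rank $0$.) A large coordinate cannot be algebraic over $\C(V_I)$, for its height would then be $o(H_k)$. Since some coordinate is large, $r_0<r$.

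We claim that every nonempty set $J$ of tilted coordinates satisfies
\begin{equation}\label{E.tilted}
\dim V_{I\cup J}\ge r_0+|J|+1 .
\end{equation}
Otherwise take a minimal $J$ for which this fails. By minimality and the preceding remark, $\dim V_{I\cup J'}\ge r_0+|J'|$ for all $J'\subset J$, with equality for $J'=J$. Choose a transcendence basis $\varphi_1,\dots,\varphi_{r_0}$ of $\C(V_I)$ among the affine coordinates. The markings $((\varphi_j,0),f)$ have height $o(H_k)$. Together with the small markings of the coordinates in $J$, they form a free family of $r_0+|J|$ markings of $V_{I\cup J}$. They are pairwise unlinked, since each new marking generates a field different from that of any other member. Proposition \ref{P.height} now says that the coordinates in $J$ have height $o(H_k)$, a contradiction. This proves \eqref{E.tilted}. In particular $r\ge r_0+p+1$, also when $p=0$.

Next we compare $\rk V-\rk P_k$ with the same difference for the projections $V_I$ and $P_{k,I}$, one block at a time. Suppose that a block meets $I$. Then it keeps its weight. If it has large coordinates, it has at least two members, and by the above description these large coordinates are tilted. So the difference drops by $2$ for each tilted coordinate of the block. Suppose instead that a block does not meet $I$. Then the difference drops by the number of its markings minus its weight. This is at most the number of its small markings, that is, at most $1$ for each tilted coordinate. Altogether,
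\begin{equation}\label{E.drop}
\rk V_I-\rk P_{k,I}\ \ge\ r+1-2p\ \ge\ r_0+2-p,
\end{equation}
and the first inequality is strict unless the block of every tilted coordinate meets $I$.

If $p\le1$, then \eqref{E.drop} makes $V_I$ a counterexample of smaller dimension. So $p\ge2$. This excludes (b$'$), because $p$ is at most the number of markings which are not small, hence at most $\rk P_k$. It also excludes (c), because by \eqref{E.tilted} each tilted coordinate is dominant.

In case (a) we must have $r=3$, $r_0=0$ and $p=2$. The left side of \eqref{E.drop} is then $0$, so equality holds. Thus the tilted coordinates, say $z_1$ and $z_2$, share their blocks with constant coordinates:
\[
z_1(P_k)=f^{m_k}(q),\qquad z_2(P_k)=f^{m'_k}(q'),
\]
with $q,q'$ fixed and not periodic. Both heights are comparable with $H_k$, so $|m_k|-|m'_k|$ is bounded, and we may take it constant. The pairs $(z_1(P_k),z_2(P_k))$ then lie in a single forward orbit of one of the four maps $(f^{\pm1},f^{\pm1})$. By Theorem \ref{T.bell}, the variety $V_{\{1,2\}}$ is periodic for this map. It has dimension at most $3$. By Lemma \ref{L.periodic}(iii), either one of $z_1,z_2$ is constant, or the two lie in one class of $V$. Both alternatives are false, and the proof is complete. \qed

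\section{Proof of Theorem \ref{T.three}}

If a birational map commutes with $f$, its polar curve and that of its inverse are $f$-invariant, hence empty. So $\Gamma\subset\GG$.

Suppose that infinitely many orbits meet the three curves, and that (ii) fails. By Lemma \ref{L.sym}(ii) we may discard the orbits containing an isolated fixed point of an element of sign $-1$. From each remaining orbit choose one triple in $C_1\times C_2\times C_3$. Let $V$ be a component of positive dimension of the closure of these triples. No coordinate is constant on $V$, because the orbits are distinct.

Each class of $V$ contributes at most $1$ to $\dim V$. It has weight $1$ if its curves are mirrors, and weight $2$ otherwise. Let $e$ be the number of classes of weight $2$. Then $e\ge1$ and $\rk V-\dim V\ge e$. By Theorem \ref{T.ZP}(a), one of our triples $P\in V$ is not unlikely, so
\[
\rk P\ge e\ge1 .
\]
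Move $C_2$, $C_3$, and accordingly $V$, by elements of $\Gamma$, so that $P=(q,q,q)$. The three curves remain distinct. We have $\rk P\le2$, and $q$ is not periodic.

If $z_j=\sigma\circ z_i$ on $V$ with $i\ne j$, then $\sigma$ fixes $q$, and $\sigma\ne1$ because $C_j\ne C_i$. If $C_i$ is a mirror, its involution also fixes $q$. So a trivial stabilizer of $q$ would give $e=3$, which is impossible. By Lemma \ref{L.sym}(i) the stabilizer is $\{1,\rho\}$, with $\rho$ of sign $-1$. The point $q$ is not an isolated fixed point of $\rho$, so it lies on exactly one mirror. Hence $\rk P=1$ and $e=1$.

Now at most one $C_i$ is a mirror, and the coordinates of the other curves form a single class. A class has at most two members, since the only possible relation is $z_j=\rho\circ z_i$. So one curve is the mirror of $\rho$, and $\rho$ exchanges the other two. This is (i). \qed

\section{Final remarks}\label{S.final}

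{\tt Orbits through two curves}. Let $C,C'$ be two curves and let $\mathcal M$ be an infinite set of positive integers. Then $\bigcup_{n\in\mathcal M}C\cap f^{-n}(C')$ is infinite. To see this, let $Q=0$ be the equation of $C'$. By Lemma \ref{L.pole}, after moving the curves and shifting $\mathcal M$, we may suppose that a branch of $C$ passes through $\infty_+$ and that $C'$ does not. Near that branch, $d^{-n}\dd\log(Q\circ f^n)$ tends to $\deg Q\cdot\omega$. If the union were finite, these forms, for $n\in\mathcal M$, would lie in a finite-dimensional space of rational differentials on $C$. Then $\omega$ would be rational on $C$, against Proposition \ref{P.mahler}. By Theorems \ref{T.bell} and \ref{T.henon}, each $\Gamma$-orbit meets $C$ in a finite set, so the points in the union lie in infinitely many orbits.

\medskip
{\tt The exceptions in Theorem \ref{T.three}}. In case (i), let $\rho f^l\rho=f^{-l}$. If $q\in C_1$ and $f^{ln}(q)\in C_2$, then $f^{-ln}(q)=\rho(f^{ln}(q))\in C_3$. By the previous remark, infinitely many orbits meet the three curves. The same mechanism appears in \cite{CZ}, in examples for linear maps and elliptic surfaces.

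For an example of (ii), let $g=(x^2-y,x)$, let $C$ be the diagonal, and take $\Gamma=\langle g^7\rangle$ with the mirrors $C$, $g(C)$, $g^3(C)$. A point of $C\cap g^{-n}(C)$ is fixed by $g^{2n}$. If $7\nmid n$, its $\Gamma$-orbit is therefore its whole $g$-orbit, and meets the three curves. Again there are infinitely many such orbits. Here (i) fails, since the involution of $g^a(C)$ sends $g^b(C)$ to $g^{2a-b}(C)$, and $\{0,1,3\}$ is not an arithmetic progression modulo $7$.

\medskip
{\tt What remains open}. The first case of Conjecture \ref{C.ZP} not covered here has dimension four. Take $V=C\times Y$, where $C\subset(\A^2)^3$ is a curve and $Y\subset(\A^2)^2$ is a hypersurface. The problem concerns the points $(q_1,q_2,q_3)\in C$ such that $q_3$ lies on some mirror and $(f^m(q_1),f^m(q_2))\in Y$ for some $m$. Two tilted coordinates are then attached to moving points of much smaller height. Theorem \ref{T.bell} handles this when $q_1,q_2$ are fixed, and we have no substitute for it when they move.

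Our arguments use both the invertibility of $f$ and its attracting point at infinity. So they do not settle the Question for non-invertible maps, nor for automorphisms of positive entropy of projective surfaces.

\end{document}
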